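\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\gf}{\varphi}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\SL}{\widetilde{SL}(2,\RR)}

\begin{document}

\title{Exact $G_2$-structures on compact 7-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the sphere-filling curves of Cannon and Thurston, we construct compact 7-manifolds with a $G_2$-structure whose defining 3-form is exact. They are products of a compact quotient of $\SL$ with a circle bundle over a fibred hyperbolic 3-manifold. On these manifolds every class of degree three is represented by a closed $G_2$-structure. Hence, unlike symplectic forms and metrics with holonomy $G_2$, closed $G_2$-structures obey no general nondegeneracy condition in cohomology. We give both formal and nonformal examples.
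\end{abstract}

\maketitle

\section*{Introduction}

On a compact manifold, the cohomology class of a symplectic form cannot vanish. The same is true for the 3-form $\gf$ of a compact manifold with holonomy $G_2$, and in that case
\begin{equation}\label{E:lefschetz}
[\gf]\cup : H^2(M,\RR)\longrightarrow H^5(M,\RR)
\end{equation}
is also an isomorphism \cite{Jo00}. Cavalcanti \cite{Ca06} used this Lefschetz-like property to treat the two geometries together and proved that it forces formality when $b_2$ is small; see also \cite{CN20}. It does not force formality in general, as Mart\'in-Merch\'an has found a nonformal simply-connected compact manifold with holonomy $G_2$ \cite{MM26}. For the recent $Spin(7)$ examples, including one due to Milivojevi\'c, see \cite{Ba26}.

The direct counterpart of a symplectic form in seven dimensions is a \emph{closed $G_2$-structure}, that is, a closed 3-form which is everywhere positive. How much of the topology implied by special holonomy is already implied by such a form? To our knowledge, even the first instance of this question has been open: it was not known whether the class $[\gf]$ can be zero on a compact manifold (see \cite{FMR23,Ke}). We show that it can.

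\begin{theorem}\label{T:main}
Let $X$ be the quotient of $\SL$ by a cocompact lattice. Let $N$ be a compact oriented hyperbolic 3-manifold which fibres over the circle, and let $Y\to N$ be the bundle of unit vectors tangent to the fibres. Then the compact 7-manifold $M=X\times Y$ has a smooth $G_2$-structure whose 3-form is exact.
\end{theorem}

All compact manifolds in this paper have empty boundary. By Thurston's theorem \cite{Th98}, the mapping torus of any orientation-preserving pseudo-Anosov map of a surface of genus at least two can be used as $N$.

For the form of Theorem \ref{T:main} the map \eqref{E:lefschetz} is zero, although $b_2(M)$ can be arbitrarily large. There are two further contrasts with symplectic geometry.

\begin{corollary}\label{C:main}
Let $M$ be as in Theorem \ref{T:main}.
\begin{enumerate}
\item Every class in $H^3(M,\RR)$ contains a closed $G_2$-structure.
\item There is a nonempty $C^0$-open set of $G_2$-structures on $M$, none of which has a compact associative submanifold.
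\end{enumerate}
\end{corollary}

One reason for the interest in exact $G_2$-structures is Bryant's Laplacian flow \cite{Br06}, since a compact soliton of this flow is either torsion-free or exact \cite{Li13}. Earlier results on compact exact $G_2$-structures were negative. They have no nonzero infinitesimal automorphisms \cite{PR19}, and although they exist on some unimodular Lie algebras \cite{FFR20}, none is induced by a left-invariant form on a compact quotient of a Lie group \cite{FMR23}. Further restrictions are given in \cite{Ke}.

Our construction has two sources. The local formula for $\gf$ is modelled on the left-invariant closed $G_2$-structures of Fino and Raffero \cite{FR19} on products of $\SL$ with a 4-dimensional solvable group. We replace a compact quotient of the solvable group by $Y$. This manifold is foliated by hyperbolic 3-manifolds, and the Cannon--Thurston map \cite{CT07} singles out a point at infinity on each leaf. Flowing towards that point is the idea behind the counterexamples of Fenley, Mann and Potrie \cite{FMP26} to the Verjovsky conjecture on Anosov flows. We also use a measure to choose the differentiable structure transverse to the leaves, a device known from the theory of Anosov systems \cite{Cw93,As08}. We claim no originality for these ingredients, and we prove what we need about $Y$ directly from the theorem of Cannon and Thurston. The new point is that the flux of the flow is an exact 3-form which, despite its low regularity, can be completed to an exact positive form on $X\times Y$.

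In Section \ref{background} we recall positive forms, a smoothing lemma and the Cannon--Thurston map. In Section \ref{bundle} we construct the forms we need on $Y$, and in Section \ref{proof} we prove Theorem \ref{T:main} and Corollary \ref{C:main}. Section \ref{examples} contains examples and some remarks on what remains open.

\section{Positive forms and Cannon--Thurston maps}\label{background}

The material in this section is known. We include short proofs of the two lemmas, in the form in which they will be used.

Let $V$ be a real vector space of dimension 7. We call $(a_1,a_2,a_3,\theta)$ a \emph{coframe} if the $a_j$ are complex-valued linear forms on $V$, $\theta$ is a real one, and $\theta$ together with the real and imaginary parts of the $a_j$ is a basis of $V^*$.

\begin{definition}
A 3-form on $V$ is \emph{positive} if, in some coframe, it is equal to
$$\re(a_1\wedge a_2\wedge a_3)+\frac{i}{2}\sum_{j=1}^3 a_j\wedge\overline{a_j}\wedge\theta .$$
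A \emph{$G_2$-structure} on a 7-manifold is a smooth 3-form which is positive at every point. It is \emph{closed}, or \emph{exact}, if the 3-form is.
\end{definition}

The positive forms are an open orbit of $GL(V)$, with stabilizer $G_2$ \cite{Br06}. We will recognize them by the following criterion (cf. \cite{Do18}).

\begin{lemma}\label{L:linear}
Let $(a_1,a_2,a_3,\theta)$ be a coframe and let $J$ be the complex structure on $\ker\theta$ for which the $a_j$ are complex linear. If $\omega$ is a real 2-form with $\omega(v,Jv)>0$ for all nonzero $v\in\ker\theta$, then $\re(a_1\wedge a_2\wedge a_3)+\omega\wedge\theta$ is positive.
\end{lemma}

\begin{proof}
Modulo multiples of $\theta$, we can write
$$\omega=\omega_1+\re(c_1a_2\wedge a_3+c_2a_3\wedge a_1+c_3a_1\wedge a_2),$$
where $\omega_1$ is a positive $(1,1)$-form in the $a_j$. Replacing $a_j$ by $a_j+c_j\theta$ absorbs the second summand into $\re(a_1\wedge a_2\wedge a_3)$ and does not change $\omega_1\wedge\theta$. So we may assume that $\omega=\omega_1$. Take a unitary basis $w_j$ for $\omega_1$, so that $a_1\wedge a_2\wedge a_3=c^3\,w_1\wedge w_2\wedge w_3$ for some complex number $c\neq0$. The coframe $(cw_1,cw_2,cw_3,|c|^{-2}\theta)$ puts the form in the required shape.
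\end{proof}

Our forms will at first be only continuous, and defined on a manifold of class $C^1$.

\begin{definition}
A continuous form $\alpha$ on a $C^1$ manifold has \emph{continuous differential} $d\alpha$ if, in a chart around each point, there are smooth forms $\alpha_j$ with $\alpha_j\to\alpha$ and $d\alpha_j\to d\alpha$ uniformly.
\end{definition}

The choice of $C^1$ chart does not matter. Indeed, a change of charts $F$ is locally a $C^1$ limit of smooth maps $F_j$, and then $F_j^*\alpha_j\to F^*\alpha$ and $dF_j^*\alpha_j=F_j^*d\alpha_j\to F^*d\alpha$ uniformly. In any compatible smooth structure, $d\alpha$ is the differential of $\alpha$ in the sense of distributions.

\begin{lemma}\label{L:smoothing}
Let $\alpha$ be a continuous form with continuous differential on a compact oriented smooth manifold. There are smooth forms $\alpha_t$ with $\alpha_t\to\alpha$ and $d\alpha_t\to d\alpha$ uniformly as $t\to0$. If $d\alpha=0$ and $\int\alpha\wedge\gamma=0$ for every smooth closed form $\gamma$ of complementary degree, then the $\alpha_t$ can be taken to be exact.
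\end{lemma}

\begin{proof}
Fix a smooth metric and let $\alpha_t=e^{-t\Delta}\alpha$. The heat operator is smoothing, commutes with $d$, and converges uniformly to the identity on each continuous form \cite[Chapter 2]{BGV}. This proves the first claim. Under the extra hypotheses, $\alpha_t$ is closed and has the same harmonic projection as $\alpha$, namely zero.
\end{proof}

Now let $N$ be as in Theorem \ref{T:main}. We may assume that its fibre $S$ is connected; it then has genus at least two. Write $\Gamma=\pi_1(N)$ and $K=\pi_1(S)$. The group $\Gamma$ acts by isometries on $\HH^3$, which we view as the unit ball with boundary $S^2$. It also acts on its normal subgroup $K$ by conjugation, and hence on the circle at infinity $\partial K$ of the universal cover $\widetilde S$. This action preserves orientation, and it is minimal because the action of $K$ is.

\begin{theorem}[Cannon and Thurston \cite{CT07}; see also \cite{Mj14}]\label{T:CT}
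The inclusion $\widetilde S\subset\HH^3$ extends continuously to a map $\widetilde S\cup\partial K\to\HH^3\cup S^2$. The boundary map $h:\partial K\to S^2$ is onto, and each of its fibres is finite.
\end{theorem}

The map $h$ is equivariant under the whole of $\Gamma$. Indeed, if $k_j\in K$ tend to $\xi\in\partial K$, then $k_jx\to h(\xi)$ for every $x\in\HH^3$, so
$$h(\gamma\xi)=\lim\gamma k_j\gamma^{-1}x=\gamma h(\xi).$$

Finally, let $m$ be the round probability measure on $S^2$, and let
$$P(x,p)=\frac{1-|x|^2}{|x-p|^2},\qquad x\in\HH^3,\quad p\in S^2,$$
be the Poisson kernel. If $|\gamma'(p)|$ denotes the conformal factor of $\gamma\in\Gamma$ at $p$, then
\begin{equation}\label{E:poisson}
P(\gamma x,\gamma p)\,|\gamma'(p)|=P(x,p)\qquad\text{and}\qquad\int_{S^2}P(x,p)^2\,dm(p)=1.
\end{equation}
In upper half-space coordinates with $p$ at infinity, $P(\cdot,p)$ is a constant multiple of the height.

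\section{An exact 3-form on the circle bundle}\label{bundle}

In this section we describe $Y$ as a flat circle bundle of class $C^1$ and construct a coframe on it. The first step is to parametrize the curve $h$ by the area that it sweeps out.

\begin{proposition}\label{P:measure}
There is an identification $\partial K=\RR/\Z$, with coordinate $\xi$, such that $h_*(d\xi)=m$ and every $\gamma\in\Gamma$ acts as a $C^1$ diffeomorphism with derivative $|\gamma'(h(\xi))|^2$.
\end{proposition}

\begin{proof}
Let $\nu_p$ be the uniform probability measure on the finite set $h^{-1}(p)$. The number of points of $h^{-1}(p)$ in a half-open arc $I$ is a Borel function of $p$. To see this, subdivide $I$ more and more finely and count the half-open subarcs whose image contains $p$. We can therefore define a probability measure on $\partial K$ by
$$\mu(A)=\int_{S^2}\nu_p(A)\,dm(p),$$
and $h_*\mu=m$. Since $h$ is equivariant, $\nu_{\gamma p}(\gamma A)=\nu_p(A)$, and a change of variables gives
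\begin{equation}\label{E:conformal}
\mu(\gamma A)=\int_{S^2}\nu_p(A)\,|\gamma'(p)|^2\,dm(p)=\int_A|\gamma'\circ h|^2\,d\mu .
\end{equation}

The measure $\mu$ has no atoms, because $m$ has none. By \eqref{E:conformal} its support is $\Gamma$-invariant, so it is the whole circle. Hence $\mu$-length from a base point is a homeomorphism $\partial K\to\RR/\Z$. In this coordinate, \eqref{E:conformal} says that $\gamma$ is a primitive of the positive continuous function $|\gamma'\circ h|^2$.
\end{proof}

From now on we let
$$Y=(\HH^3\times\RR/\Z)/\Gamma,\qquad \pi:Y\to N;$$
Proposition \ref{P:bundle} will show that this is the manifold in Theorem \ref{T:main}. It is a compact oriented $C^1$ manifold with charts $U\times\RR/\Z$, for $U\subset N$, whose transition maps are of the form $(x,\xi)\mapsto(x,\gamma\xi)$. The sets where $\xi$ is constant are the \emph{leaves}, and $TY$ is the direct sum of $\pi^*TN$ and the tangent line to the circles. A form is \emph{horizontal} if it has no $d\xi$ component. We write $d_x$ for the exterior derivative along the leaves.

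A section of a tensor bundle pulled back from $N$ is \emph{leafwise $C^1$} if it and its first derivatives in $x$ are continuous in $(x,\xi)$. Convolution in the charts, together with a partition of unity on $N$, gives three facts:
\begin{enumerate}
\item[(a)] A continuous section is a uniform limit of $C^1$ sections.
\item[(b)] A leafwise $C^1$ section is a limit of $C^1$ sections, uniformly together with the first derivatives in $x$.
\item[(c)] A horizontal form with $C^1$ coefficients has continuous differential. If $w$ is a horizontal form on a chart which is only leafwise $C^1$, then $w\wedge d\xi$ has continuous differential $d_xw\wedge d\xi$.
\end{enumerate}

Abbreviate $P(x,h(\xi))$ to $P$, and set
$$\tau=d_x\log P,\qquad\theta=P^2\,d\xi .$$
By \eqref{E:poisson} and Proposition \ref{P:measure}, both forms are $\Gamma$-invariant, so they are defined on $Y$. The form $\tau$ is leafwise $C^1$. It is dual to the unit section $T$ of $\pi^*TN$ which points from $x$ towards $h(\xi)$. The form $\theta$ is continuous, and
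\begin{equation}\label{E:length}
\int_{\RR/\Z}P(x,h(\xi))^2\,d\xi=1\qquad\text{for all }x\in\HH^3 .
\end{equation}

\begin{proposition}\label{P:bundle}
The bundle $Y\to N$ is $C^1$ isomorphic to the smooth bundle of unit vectors tangent to the fibres of $N\to S^1$. The oriented plane bundle $T^\perp\subset\pi^*TN$ is trivial.
\end{proposition}

\begin{proof}
Use the fibration to write $\HH^3=\widetilde S\times\RR$. Uniformizing the fibres of $N$ gives a smooth $\Gamma$-invariant family of hyperbolic metrics $g_t$ on the planes $\widetilde S\times\{t\}$. For $t$ in a compact interval these metrics are uniformly bi-Lipschitz, and each has $\partial K$ as its circle at infinity.

Given $x=(y,t)$ and $\xi\in\partial K$, let $c(s)$ be the unit speed $g_t$-geodesic ray from $y$ to $\xi$. By the stability of quasigeodesics, $c(s)\in\widetilde S\cup\partial K$ depends continuously on $(x,\xi)$ and $s\in[0,\infty]$. The map $(x,\xi)\mapsto\dot c(0)$ is then a topological isomorphism from $Y$ to the unit tangent bundle of the fibres.

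By \eqref{E:length}, each circle of $Y$ has $\theta$-length one. In a chart, the arc length $\int_0^\xi P^2\,d\xi$ is a $C^1$ function of $(x,\xi)$, and in another chart it differs from this by a $C^1$ function of $x$. So $Y$ is a principal circle bundle of class $C^1$, and it is $C^1$ isomorphic to the smooth one with the same Euler class. This proves the first claim.

For the second, note that the hyperbolic distance from $(y,t)$ to $(y,0)$ is at most a constant times $|t|$. Hence Theorem \ref{T:CT} gives a continuous map
$$(\widetilde S\cup\partial K)\times\RR\to\HH^3\cup S^2$$
which sends $(\xi,t)$ to $h(\xi)$. For $s\in(0,\infty]$, let $T_s(x,\xi)$ be the unit vector at $x$ pointing along the geodesic of $\HH^3$ towards the image of $(c(s),t)$. This point is never $x$, so $T_s$ is well defined, and it is $\Gamma$-equivariant. As $s\to0$, $T_s$ converges to the unit vector $T_0$ in the direction $\dot c(0)$. We obtain a homotopy of unit sections of $\pi^*TN$ from $T_0$ to $T_\infty=T$, and so $T^\perp\cong T_0^\perp$. The oriented plane bundle $T_0^\perp$ is trivial, because it contains the unit normal to the fibres of $N\to S^1$.
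\end{proof}

We give $Y$ the smooth structure provided by this proposition, for which $\pi$ is smooth. The Euler class of $Y$ evaluates to $\pm\chi(S)\neq0$ on $S$, so the Gysin sequence gives
\begin{equation}\label{E:gysin}
H^1(Y,\RR)=\pi^*H^1(N,\RR).
\end{equation}

\begin{proposition}\label{P:forms}
There are leafwise $C^1$ horizontal 1-forms $\eta_1,\eta_2$ on $Y$, with $(\tau,\eta_1,\eta_2)$ orthonormal on the leaves, and a continuous real horizontal 1-form $\kappa$ with the following properties.
\begin{enumerate}
\item The complex form $\eta=\eta_1+i\eta_2$ satisfies $d_x\eta=(i\kappa-\tau)\wedge\eta$.
\item The form $\theta$ has continuous differential $d\theta=2\tau\wedge\theta$.
\item The form $\lambda=\eta_1\wedge\eta_2\wedge\theta$ is a uniform limit of smooth exact forms.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{P:bundle}, $T^\perp$ has a continuous unit section. Approximate it by a $C^1$ section of $\pi^*TN$, project to $T^\perp$ and normalize. The result is leafwise $C^1$, because $T$ is. Complete it and $T$ to an oriented orthonormal frame, and let $(\tau,\eta_1,\eta_2)$ be the dual coframe.

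On a fixed leaf $\HH^3\times\{\xi\}$, take upper half-space coordinates $(z,y)\in\mathbb C\times\RR_{>0}$ with $h(\xi)$ at infinity. After conjugating $z$ if necessary, we have
$$P=\mathrm{const}\cdot y,\qquad\tau=\frac{dy}{y},\qquad\eta=e^{i\psi}\,\frac{dz}{y}$$
for a real $C^1$ function $\psi$. This gives (1) with $\kappa=d_x\psi$. The map $\kappa\mapsto\kappa\wedge\eta$ is injective on real 1-forms, so $\kappa$ is determined by $d_x\eta$, and is therefore well defined and continuous on $Y$.

Claim (2) follows from (c) and $d_x(P^2)=2P^2\tau$.

For (3), observe that on each leaf $P^2\eta_1\wedge\eta_2$ is a constant multiple of $i\,dz\wedge d\bar z$. So $d\lambda=0$, by (c). If $*$ is the Hodge star of $\HH^3$, we also have
$$P^2\eta_1\wedge\eta_2=P^2*\tau=\tfrac12*d_x(P^2).$$
By \eqref{E:length}, the integral of $\lambda$ along the circles of $Y$ is thus
$$\tfrac12*d_x\int_{\RR/\Z}P^2\,d\xi=0.$$
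It follows that $\int_Y\lambda\wedge\pi^*\alpha=0$ for every 1-form $\alpha$ on $N$. Also $\int_Y\lambda\wedge dg=0$ for every smooth function $g$, since $d\lambda=0$. By \eqref{E:gysin}, $\lambda$ pairs to zero with all smooth closed 1-forms, and Lemma \ref{L:smoothing} applies.
\end{proof}

\section{The exact $G_2$-structure}\label{proof}

In this section we combine the forms of Proposition \ref{P:forms} with an invariant coframe on $X$.

Write $X$ as a left quotient of $\SL$. It has a coframe $e^1,e^2,e^3$, induced by left-invariant forms, such that
$$de^1=e^2\wedge e^3,\qquad de^2=e^3\wedge e^1,\qquad de^3=-e^1\wedge e^2 .$$
With $E=e^1+ie^2$, the first two equations become $dE=ie^3\wedge E$. We regard all our forms as forms on $M=X\times Y$, and again call a form horizontal if it has no $d\xi$ component.

\begin{proof}[Proof of Theorem \ref{T:main}]
We first find a continuous positive form, then change it into one which is exact in a weak sense, and finally smooth it.

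Let $\rho$ be the horizontal 3-form obtained by differentiating
$$\re(E\wedge\bar\eta)=e^1\wedge\eta_1+e^2\wedge\eta_2$$
along $X$ and along the leaves of $Y$. By Proposition \ref{P:forms}(1),
\begin{align*}
\rho&=\re\big(ie^3\wedge E\wedge\bar\eta+E\wedge(\tau+i\kappa)\wedge\bar\eta\big)\\
&=\re(\zeta\wedge E\wedge\bar\eta),\qquad\text{where }\zeta=-\tau+i(e^3-\kappa).
\end{align*}
At each point $(\zeta,E,\bar\eta,\theta)$ is a coframe. Let $J$ be the corresponding complex structure on $\ker\theta$.

For a constant $C$, consider the horizontal 2-form
$$\omega=e^1\wedge e^2-2\tau\wedge e^3-C\,\eta_1\wedge\eta_2 .$$
By Proposition \ref{P:forms}(2), $d(e^3\wedge\theta)=(-e^1\wedge e^2+2\tau\wedge e^3)\wedge\theta$. Hence
\begin{equation}\label{E:omega}
\omega\wedge\theta=-d(e^3\wedge\theta)-C\lambda .
\end{equation}
On the other hand, in terms of the coframe,
$$\omega=\frac i2E\wedge\bar E+i\,\zeta\wedge\bar\zeta+\frac{iC}2\,\bar\eta\wedge\eta-2\tau\wedge\kappa .$$
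Only the components of $\kappa$ along $\eta_1$ and $\eta_2$ contribute to $\tau\wedge\kappa$. If $k$ is the maximum of $|\kappa|$ on $Y$, then for $v\in\ker\theta$ we get
\begin{align*}
\omega(v,Jv)&\geq|E(v)|^2+2|\zeta(v)|^2+C|\eta(v)|^2-4k\,|\zeta(v)|\,|\eta(v)|\\
&\geq|E(v)|^2+|\zeta(v)|^2+(C-4k^2)|\eta(v)|^2 .
\end{align*}
Fix $C=4k^2+1$. By Lemma \ref{L:linear}, the continuous form $\rho+\omega\wedge\theta$ is positive at every point of $M$.

\medskip
The forms $\eta_1,\eta_2$ need not be differentiable in $\xi$. Using (b), approximate them, together with their derivatives in $x$, by horizontal forms $\eta_1',\eta_2'$ with $C^1$ coefficients. By (c),
$$d(e^1\wedge\eta_1'+e^2\wedge\eta_2')=\rho'+\sigma\wedge\theta,$$
where $\rho'$ and $\sigma$ are continuous and horizontal. The form $\rho'$ involves only the $\eta_j'$ and their derivatives in $x$, so it is as close to $\rho$ as we wish. Since positivity is an open condition and $M$ is compact, we can fix $\eta_1',\eta_2'$ so that $\rho'+\omega\wedge\theta$ is positive everywhere.

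We have no control on the size of $\sigma$, but it is now a fixed continuous form. So, for a large enough constant $b>0$, the form
$$\rho'+(\omega+b^{-1}\sigma)\wedge\theta$$
is positive everywhere. Apply the linear automorphism of each tangent space which fixes $\ker\theta$ and multiplies the circle direction by $b$. It fixes horizontal forms and takes $\theta$ to $b\theta$. Therefore
$$\gf_0=\rho'+(\sigma+b\,\omega)\wedge\theta$$
is positive everywhere too. By \eqref{E:omega},
\begin{equation}\label{E:phi}
\gf_0=d\big(e^1\wedge\eta_1'+e^2\wedge\eta_2'-b\,e^3\wedge\theta\big)-bC\lambda .
\end{equation}

\medskip
Finally, $\eta_1'$, $\eta_2'$ and $\theta$ are continuous forms on $Y$ with continuous differentials. By Lemma \ref{L:smoothing} there are smooth 1-forms $\alpha_1,\alpha_2,\alpha_3$ on $Y$ which, together with their differentials, are uniformly close to $\eta_1'$, $\eta_2'$ and $-b\theta$ respectively. By Proposition \ref{P:forms}(3) there is a smooth 2-form $B$ on $Y$ with $dB$ uniformly close to $-bC\lambda$. Comparing with \eqref{E:phi}, we see that the smooth exact form
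$$\gf=d\big(e^1\wedge\alpha_1+e^2\wedge\alpha_2+e^3\wedge\alpha_3+B\big)$$
can be made arbitrarily close to $\gf_0$ in the $C^0$ norm. It is then positive at every point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Let $\gf$ be an exact $G_2$-structure on $M$ and let $\gamma$ be any smooth closed 3-form. For large $t$ the form $\gf+t^{-1}\gamma$ is positive, and so is its multiple $t\gf+\gamma$. The latter is closed and represents $[\gamma]$, which proves (1).

For (2), recall that a $G_2$-structure determines a metric, and that an oriented 3-plane is \emph{associative} if the 3-form restricts to its volume form. If $\gf'$ is $C^0$-close to $\gf$, then $\gf$ is positive on every associative plane of $\gf'$. A nonempty compact associative submanifold $A$ for $\gf'$ would have $\int_A\gf>0$, contradicting Stokes' theorem.
\end{proof}

\section{Examples}\label{examples}

In this section we specialize Theorem \ref{T:main} to show that an exact $G_2$-structure neither implies nor prevents formality.

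Every automorphism of $H_1(S,\Z)$ preserving the intersection form is induced by a pseudo-Anosov map \cite{Pa82}. Choosing one without the eigenvalue 1, we get a hyperbolic mapping torus $N$ with $b_1(N)=1$. Then $b_1(Y)=1$ by \eqref{E:gysin}, and $b_2(Y)=0$ because $\chi(Y)=0$. By Poincar\'e duality, $Y$ has the real cohomology algebra of $S^1\times S^3$. We use such a $Y$ in both examples.

\begin{example}
The Brieskorn homology sphere $X=\Sigma(2,3,7)$ is a compact quotient of $\SL$ \cite{Mi75}. So $M=X\times Y$ has an exact $G_2$-structure and the real cohomology algebra of $S^1\times S^3\times S^3$. This algebra is free, hence $M$ is formal.
\end{example}

\begin{example}
Let $X$ be the unit tangent bundle of a hyperbolic surface $\Sigma$ of genus $g\geq2$. Then
$$b_1(M)=2g+1,\qquad b_2(M)=4g,\qquad b_3(M)=2g+2 .$$
In particular there are infinitely many homotopy types of compact manifolds with exact $G_2$-structures. For these structures \eqref{E:lefschetz} is the zero map on a space of dimension $4g$.

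These manifolds are not formal. Take closed 1-forms $u,v$ on $\Sigma$ with $\int_\Sigma u\wedge v=1$. On $X$ we have $u\wedge v=dw$, where $w$ has constant nonzero integral over the circle fibres. The Massey product $\langle u,u,v\rangle$ is represented by $\pm u\wedge w$, which is not exact because $\int_Xu\wedge w\wedge v\neq0$. There is no indeterminacy, since all products of classes in $H^1(X,\RR)$ vanish. As $X$ is a retract of $M$, the Massey product is also nontrivial on $M$.
\end{example}

\begin{remark}
Equations (1) and (2) of Proposition \ref{P:forms} also hold, with smooth forms and a closed $\tau$, on the mapping torus of a matrix in $SL(3,\Z)$ with one real eigenvalue greater than 1 and two non-real ones. The formula \eqref{E:phi} then gives a closed $G_2$-structure of the kind found in \cite{FR19}. It is not exact, because $\tau\wedge\lambda$ is a volume form. On our $Y$ the form $\tau$ is closed only along the leaves, and the vector $T$ runs through all directions of $N$ with uniform distribution as one goes around a circle fibre. This is what makes $\lambda$ exact.
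\end{remark}

\begin{remark}
The lift of $\gf$ to $\SL\times Y$ is invariant under left translations. These do not descend to infinitesimal automorphisms of $M$, in agreement with \cite{PR19}.

All our examples are aspherical and have $b_1\geq1$ and $b_3\geq2$. We do not decide whether a compact manifold with an exact $G_2$-structure can be simply-connected or have $b_3=0$, as $S^7$ would, nor whether there are compact expanding Laplacian solitons. Theorem \ref{T:main} does show that none of these can be ruled out by an argument which uses only compactness and the exactness of $\gf$.
\end{remark}

\end{document}
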